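\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\re}[1]{\textbf{(\ref{#1})}}
\newenvironment{stm}[1]{\par\medskip\refstepcounter{equation}\noindent
  \textbf{(\theequation) #1.}\ \itshape}{\par\medskip}
\newenvironment{pf}[1][]{\par\noindent\emph{Proof#1.}\ }{\hfill$\Box$\par\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\E}{\mathbb E}
\newcommand{\Hy}{\mathbf H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\ch}{ch}
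\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Mirror symmetry for the cohomology ring\smallskip\\
of the moduli space of Higgs bundles}

\bigskip\bigskip

\noindent
For the groups $\GL(n)$ and $\PGL(n)$, universal classes generate the
cohomology ring of the moduli space of stable Higgs bundles on a curve.
This was shown in rank 2 by Hausel and Thaddeus \cite{ht1}, who also found
the relations \cite{ht2}, and in every rank by Markman \cite{mar}.

For $\SL(n)$ they do not. The $n$-torsion points of the Jacobian act on the
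moduli space, fixing the universal classes but not the whole cohomology
\cite{hit}. Hausel and Thaddeus \cite{ht3} predicted that mirror symmetry
accounts for the remaining, or \emph{variant}, classes: they should match
the twisted sectors in the orbifold cohomology of the moduli space for the
Langlands dual group. Groechenig, Wyss and Ziegler \cite{gwz} proved the
resulting equality of Hodge numbers, and Maulik and Shen \cite{ms1} realized
it by an isomorphism of vector spaces. Neither result involves the cup
product.

We prove here that the mirror spaces have isomorphic cohomology
\emph{rings}, by an isomorphism matching their universal classes. This holds
in every rank, and for every dual pair of groups isogenous to $\SL(n)$. It
determines the ring for $\SL(n)$ from the rings for $\PGL(r)$ on \'etale
covers of the curve, and it supplies generators.

The closest earlier work on products is that of Wen \cite{wen}, who shows
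that variant classes multiply to zero and that the perverse filtration is
multiplicative. What remained unknown was how the universal classes act on
the variant ones. Our theorem also contains the fact, due to de Cataldo,
Maulik, Shen and Zhang \cite{dcmsz}, that the invariant subring does not
depend on the degree. In a different direction, Jiang and Tseng \cite{jt}
compare quantum multiplication by divisors on the two sides.

The difficulty is that a universal class acts on the direct image of the
Hitchin map through a higher extension of perverse sheaves, which cannot be
read off from the general fibers. A first extension can be. And each
universal class is, to leading order, the push-forward of a power of one
class of this simpler kind, living on the space of eigenlines of the Higgs
field. The idea of treating such a Chern class as a first extension is due to
Yun \cite{yun}. The method of adding poles, applying Ng\^o's support theorem
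\cite{ngo} with or without flags, and removing the poles by vanishing cycles
is due to Maulik and Shen \cite{ms1,ms2}. The new step is to identify the
extension on every sector at once, in terms that do not refer to the sector.

One recent result is needed: the $P=W$ theorem for $\SL(r)$, which in
composite rank is so far available only in preprints \cite{oai,su}. It is
used only in \S\ref{split}. Without it, the main comparison \re{modules}
still holds for the associated graded modules of the perverse filtration. We
prove nothing about groups outside type A.

\emph{Outline of the paper.}
The results are stated in \S\ref{results}. Section \ref{covers} collects
facts about covers and spectral curves, and \S\ref{symbols} makes precise
the phrase ``to leading order.'' The next three sections concern Higgs
fields with many poles. In \S\ref{support} each sector is shown to have a
single support, in \S\ref{generic} it is computed at a general point of that
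support, and in \S\ref{compare} the sectors are compared. Section
\ref{poles} removes the poles. Section \ref{split} shows that the lower-order
terms can be discarded, and \S\ref{rings} deduces the statements about rings.

\emph{Notation and conventions.}
We fix $n\ge2$ and a smooth complex projective curve $C$ of genus $g\ge2$,
with canonical bundle $K$ and Jacobian $J$. The integers $d,d',e$ are prime
to $n$. Cohomology has complex coefficients. The group
$\Ga=J[n]=H_1(C,\Z/n)$ is written additively. A line bundle $\ka\in\Ga$ is
regarded as a character of $\Ga$ through its monodromy; this is the Weil
pairing. A subscript $\ka$ denotes the isotypic part, and $\Sigma^\perp$ the
annihilator of a subgroup $\Sigma\subset\Ga$.

\section{Statement of results}\label{results}

Fix a line bundle $\Xi$ of degree $d$. Let $M_d$ be the moduli space of stable
Higgs bundles $(E,\phi)$ of rank $n$ with $\det E\cong\Xi$ and $\tr\phi=0$.
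It is smooth of dimension $2(n^2-1)(g-1)$, and is diffeomorphic to the
twisted $\SL(n)$ character variety. The group $\Ga$ acts by tensor product,
preserving the Hitchin map $h:M_d\to A$.

Let $\E$ be a universal bundle on $M_d\times C$, and put formally
$\bar\E=\E\otimes(\det\E)^{-1/n}$. The K\"unneth components of
$\ch_k\bar\E$, for $k\ge2$, are the \emph{universal classes of weight $k$}.
Let $\U$ be the free graded-commutative algebra on symbols for them. Markman's
theorem says that $\U$ surjects on the ring $R_d=H^*(M_d)^\Ga$.

If $\ga\in\Ga$ has order $m$, its fixed locus $M_d^\ga$ has codimension
$2c_\ga$, where $c_\ga=n^2(g-1)(1-1/m)$. For $\ka\in\Ga$ define the
\emph{sector}
$$H_d(\ga,\ka)=H^{*-2c_\ga}(M_d^\ga)_\ka .$$
It is a graded $\U$-module, by restriction and cup product. It also carries
the perverse filtration $P$ of the Hitchin map, which we shift by $c_\ga$.

The orbifold $M_d/\Ga$ parametrizes $\PGL(n)$ Higgs bundles. It carries the
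gerbe $\cG$ of liftings of the universal projective bundle \cite{ht3}. On the
fixed locus of $\ga$, the power $\cG^e$ induces the flat line bundle given by
the character $\frac ed\ga$; see \cite[Appendix]{lw} and \cite[\S0.5]{ms1}.
Pull the gerbe back to $M_d/\Sigma$, for any subgroup $\Sigma\subset\Ga$. The
twisted orbifold cohomology is then
\begin{equation}\label{orb}
H^*_{\rm orb}(M_d/\Sigma,\cG^e)=\bigoplus_{\ga\in\Sigma}\
\bigoplus_{\delta\in\Sigma^\perp}H_d(\ga,\tfrac ed\ga+\delta).
\end{equation}
(The sign convention for $\cG$ is immaterial, as $M_d^{-\ga}=M_d^\ga$.) This
is a ring under the Chen--Ruan product \cite{cr,ruan}. We need to know only
that the product is graded, and that the summands with $\ga=0$ act by
restriction and cup product.

\begin{stm}{Theorem}\label{main}
For every subgroup $\Sigma\subset\Ga$ there is an isomorphism of graded
algebras
$$H^*_{\rm orb}(M_d/\Sigma,\cG^e)\cong
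H^*_{\rm orb}(M_e/\Sigma^\perp,\cG^d)$$
which preserves the universal classes and the perverse filtration. In
particular, $H^*(M_d)\cong H^*_{\rm orb}(M_e/\Ga,\cG^d)$ as algebras.
\end{stm}

If $n=ab$ and $\Sigma=J[a]$, then $\Sigma^\perp=J[b]$, and the two orbifolds
are the moduli spaces for the dual groups $\SL(n)/\mu_a$ and $\SL(n)/\mu_b$.
The theorem will follow from a comparison of individual sectors.

\begin{stm}{Theorem}\label{modules}
Suppose that $\ga,\ka$ generate the same subgroup of $\Ga$ as $\ga',\ka'$, and
that $d\ka=d'\ka'$. Then $H_d(\ga,\ka)\cong H_{d'}(\ga',\ka')$ as graded,
filtered $\U$-modules.
\end{stm}

To make the ring for $\SL(n)$ explicit, let $\De\ne0$ be a cyclic subgroup of
$\Ga$, of order $m=n/r$, and put $c_\De=n^2(g-1)(1-1/m)$. Let
$\pi:C_\De\to C$ be the associated \'etale cyclic cover. Let $R'$ and $\E'$ be
the analogues of $R_d$ and $\E$ for rank $r$ and degree $d$ on $C_\De$. Put
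$$V_\De=\ker\bigl(\pi_*:H^1(C_\De)\to H^1(C)\bigr),\qquad
\Omega_\De=R'\otimes\La^*V_\De ,$$
with $V_\De$ in degree 1. Let $\eta\in V_\De\otimes H^1(C_\De)$ be the inverse
of the intersection form on $V_\De$. Then $\Omega_\De$ is a $\U$-algebra by
the rule
\begin{equation}\label{rule}
\ch\bar\E\longmapsto\pi_*\bigl(e^\eta\ch\bar\E'\bigr).
\end{equation}
The Galois group acts on $\Omega_\De$. For any of its representations, a
superscript $\circ$ will denote the sum of the isotypic parts for the
faithful characters.

\begin{stm}{Theorem}\label{structure}
As a graded algebra,
$$H^*(M_d)\cong R_d\oplus\bigoplus_\De\Omega_\De^\circ[-2c_\De],$$
where $\De$ runs over the nonzero cyclic subgroups of $\Ga$. The second
summand is an ideal of square zero, on which $R_d$ acts through \re{rule}.
\end{stm}

\begin{stm}{Corollary}\label{generators}
The ring $H^*(M_d)$ is generated by the universal classes together with, for
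each $\De$, the image of
$\La^*(V_1\oplus\dots\oplus V_r)^\circ[-2c_\De]$. Here $V_k$ is a copy of
$V_\De$ in degree $2k-1$, mapping to $\Omega_\De$ by the K\"unneth components
of the degree $2k$ part of $e^\eta\ch\bar\E'$.
\end{stm}

\section{Covers and spectral curves}\label{covers}

Fix a reduced divisor $B$ on $C$ of even degree $b\ge2g+2$, and let $D=K(B)$.
From now until the end of \S\ref{compare}, Higgs fields take values in $D$,
and $M_d$ and $A$ have the corresponding meanings.

A subgroup $\De\subset\Ga$, cyclic or not, determines a connected \'etale
cover $C_\De\to C$ on which exactly the line bundles in $\De$ become trivial.
Its Galois group $G_\De$ is the quotient of $\Ga$ dual to $\De$. Suppose that
$m=|\De|$ divides $n$, and let $r=n/m$. Let $A_\De$ be the vector space of
polynomials $y^r+a_1y^{r-1}+\dots+a_r$, where $a_i\in H^0(C_\De,D^i)$ and
$a_1$ has zero trace down to $C$. Thus $A_0=A$. For $\De'\subset\De$, the norm
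of polynomials is a finite map $A_\De\to A_{\De'}$.

Each $a\in A_\De$ defines a spectral curve $T_a$ of degree $r$ over $C_\De$.
Write its arithmetic genus as $q_\De+g$. By Riemann--Roch,
\begin{equation}\label{dims}
q_\De=\tfrac12n(r-1)\deg D+(n-1)(g-1),\qquad\dim A_\De=q_\De+(n-1)b .
\end{equation}

Now let $\rho:S\to C$ be a finite map, of degree $k$ dividing $n$, from a
smooth connected curve. Fix a line bundle $\Xi'$ on $C$ of degree congruent to
$d$ mod $n$. Let $\Pi(S)$ be the set of components of
$\{L\in\Pic S:\Nm L\cong\Xi'\}$.

\begin{stm}{Lemma}\label{components}
Let $\De$ be the kernel of $\rho^*:J\to\Jac S$.

{\rm(a)} The group $\De$ lies in $\Ga$, the map $\rho$ lifts to $C_\De$, and
$\Pi(S)$ is a $G_\De$-torsor. The action of $L\in\Ga$ by tensor product with
$\rho^*L^{n/k}$ is given by the projection $\Ga\to G_\De$.

{\rm(b)} The norm is a bijection $\Pi(S)\to\Pi(C_\De)$. A deck transformation
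$\sigma$ acts on $\Pi(C_\De)$ as translation by $d\sigma$.
\end{stm}

\begin{pf}
Since $\Nm\rho^*=k$, we have $\De\subset\Ga$. Write the Jacobians as
$H_1(\,\cdot\,,\mathbb R)/H_1(\,\cdot\,,\Z)$, so that the norm is $\rho_*$. The
component group of its kernel is $H_1(C,\Z)/\rho_*H_1(S,\Z)$. The characters
of this group are the elements of $\De$, so it is $G_\De$. If
$L=\lambda/n$, then $\rho^*L^{n/k}$ is represented by a real class with norm
$\lambda$, so it lies in the component $\lambda$. This proves (a) and the
first part of (b). Finally, for $t\in C_\De$, a path from $t$ to $\sigma t$
projects to a loop of class $\sigma$. So $\sigma t-t$ lies in the component
$\sigma$, and the last claim follows by writing $L$ as a divisor.
\end{pf}

For a cyclic group $\langle\ga\rangle$ we write $C_\ga$, $G_\ga$, $A_\ga$ and
$q_\ga$, and $\pi:C_\ga\to C$. Let $N$ be the moduli space of stable Higgs
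bundles $(F,\phi)$ of rank $r$ on $C_\ga$ with $\det\pi_*F\cong\Xi$ and
$\tr\pi_*\phi=0$. The following facts are standard, and also hold with $K$ in
place of $D$ \cite{nr}, \cite[\S7]{ht3}, \cite[\S1]{ms1}. The variety $N$ is
smooth, and its Hitchin map to $A_\ga$ is projective. Direct image makes $N$
an \'etale $G_\ga$-cover of $M_d^\ga$, compatibly with $\Ga$. And if $N^+$ is
the moduli space with no condition on determinant or trace, then
\begin{equation}\label{gl}
N\times J\times H^0(C,D)\longrightarrow N^+,\qquad
(F,\phi,L,\omega)\mapsto(F\otimes\pi^*L,\phi+\omega)
\end{equation}
is an \'etale $\Ga$-cover. For our $D$, the dimension of $N$ is
$\dim A_\ga+q_\ga$.

Let $\mathsf P_a$ be the group of line bundles on $T_a$ having degree zero on
each component and trivial norm on $C$. It contains the image of $\Ga$, and
acts on the fiber $N_a$ by tensor product.

\begin{stm}{Lemma}\label{integral}
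Let $a\in A_\ga$, and suppose that $T_a$ is integral, with normalization
$S_a$. Then the irreducible components of $N_a$ correspond to the elements of
$\Pi(S_a)$, for a line bundle $\Xi'$ independent of $a$. If $\ka$ is trivial
on $S_a$, then $H^{2q_\ga}(N_a)_\ka$ has dimension one. If not, then
$H^*(N_a)_\ka=0$.
\end{stm}

\begin{pf}
The fiber parametrizes torsion-free sheaves of rank one on $T_a$ with a
condition on the determinant \cite{bnr}. Line bundles are dense in the
compactified Jacobian \cite{aik}, and hence, by \re{gl}, in $N_a$. For them
the condition reads $\Nm L\cong\Xi'$, where
$$\Xi'=\Xi\otimes\det\pi_*(\cO\oplus D^{-1}\oplus\dots\oplus D^{1-r})^{-1}.$$
This has degree $d+\frac12n(r-1)\deg D$, which is $d$ mod $n$ because $\deg D$
is even. Pull-back to $S_a$ preserves norms, and is surjective with connected
kernel. So the components are as stated, and \re{components} gives the claim
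about $H^{2q_\ga}$. If $\ka$ is nontrivial on $S_a$, then by \re{components}
it is nontrivial on some element of $\Ga$ mapping to the identity component
of $\mathsf P_a$. Such an element acts trivially on cohomology.
\end{pf}

\begin{stm}{Lemma}\label{open}
Suppose that $|\De|$ divides $n$. The image of $A_\De$ in $A$ has a smooth
dense open subset $U$ over which $A_\De$ is an \'etale $G_\De$-cover
$\tilde U$, with the following properties.

{\rm(a)} The spectral curve of $\tilde a\in\tilde U$ is smooth and connected,
and is the normalization $S_a$ of the spectral curve of its image $a\in U$.
The kernel of $J\to\Jac S_a$ is $\De$.

{\rm(b)} Let $\cL_\chi$ be the rank one local system on $U$ defined by
$\tilde U$ and a character $\chi\in\De$ of $G_\De$. If $\ga,\ka\in\De$, then
$$(R^{2q_\ga}h_*\C_{M_d^\ga})_\ka|_U\cong\cL_{d\ka}.$$
\end{stm}

\begin{pf}
A general spectral curve $S$ over $C_\De$ is smooth and connected \cite{bnr}.
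Its $G_\De$-conjugates are distinct, because $G_\De$ acts faithfully on the
space of coefficients $a_1$. So $S$ maps birationally to the spectral curve
of $a$, and $a$ determines $\tilde a$ up to $G_\De$. If the kernel in (a) were
a larger group $\De'$, then $\tilde a$ would come from $A_{\De'}$, which has
smaller dimension by \re{dims}. This proves (a).

In the same way, the preimage of $a$ in $A_\ga$ is one free $G_\ga$-orbit, so
the fiber of $M_d^\ga$ over $a$ is a fiber of $N$ as in \re{integral}. A
choice of $\tilde a$ gives a map $S_a\to C_\De$, and so labels the components
of this fiber by the fixed set $\Pi(C_\De)$. By \re{components}, changing
$\tilde a$ by $\sigma$ translates the labels by $d\sigma$, while $\Ga$
translates them through $\Ga\to G_\De$. Taking $\ka$-parts gives (b), with a
convention for $\cL_\chi$ that is the same for all $d$, $\ga$ and $\ka$.
\end{pf}

\section{Symbols}\label{symbols}

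By the decomposition theorem \cite{bbd}, each complex we shall meet can be
written as $\cK\cong\bigoplus_i\cP^i[-i]$, where the perverse cohomology
sheaves $\cP^i$ are semisimple. A morphism $f:\cK\to\cK'[j]$ then has
components
$$f_s\in\bigoplus_i\Ext^{j-s}(\cP^i,\cP'^{\,i+s}),\qquad s\le j .$$
Say that $f$ has \emph{order $\le k$} if $f_s=0$ for $s>k$. In that case call
$f_k$ its \emph{symbol}. Two splittings differ by the identity plus a
morphism of negative order, so these notions are independent of the
splitting.

The following properties are immediate. Under composition, orders add and
symbols multiply. A functor exact for the perverse $t$-structure preserves
orders and symbols. Cup product with a cohomology class of the base has order
$\le0$. On hypercohomology, a morphism of order $\le k$ raises the perverse
filtration by at most $k$, and acts on the associated graded through its
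symbol.

Say that $\cK$ has \emph{strict support} $Z$ if every simple summand of every
$\cP^i$ has support $Z$. Direct image by a finite map takes a complex with
strict support to another.

\begin{stm}{Lemma}\label{ext}
Let $\cP,\cP'$ be semisimple perverse sheaves with the same strict support
$Z$. Restriction to a dense open subset of $Z$ is bijective on
$\Hom(\cP,\cP')$ and injective on $\Ext^1(\cP,\cP')$.
\end{stm}

\begin{pf}
Let $i$ be the inclusion of the complement. Then $i^*\cP$ lies in perverse
degrees $\le-1$, and $i^!\cP'$ in degrees $\ge1$. So
$\Hom(i^*\cP,i^!\cP'[j])=0$ for $j\le1$. Now use the long exact sequence for
restriction.
\end{pf}

Attach to $(d,\ga,\ka)$ the variety $X=M_d^\ga$ and the complexes
$$\cK=\bigl(Rh_*\C_X[\dim X]\bigr)_\ka\ \hbox{ on }A,\qquad
\cK_C=\cK\boxtimes\C_C\ \hbox{ on }A\times C .$$
Cup product with $\ch_k\bar\E$ is a morphism $u_k:\cK_C\to\cK_C[2k]$. The goal
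of the next three sections is the following statement.

\begin{stm}{Theorem}\label{key}
The morphism $u_k$ has order $\le k$. Under the hypotheses of \re{modules},
the complexes attached to $(d,\ga,\ka)$ and $(d',\ga',\ka')$ have isomorphic
perverse cohomology sheaves on $A$, by isomorphisms whose pull-backs to
$A\times C$ commute with the symbols of all the $u_k$.
\end{stm}

\section{Eigenlines and supports}\label{support}

Fix $(d,\ga,\ka)$, and let $q=q_\ga$. Let $\hat N$ be the space of quadruples
$(F,\phi,t,\ell)$, where $(F,\phi)\in N$, $t\in C_\ga$, and $\ell\subset F_t$
is a line preserved by $\phi$. It is the zero locus of a section of
$\Hom(\ell,F_t/\ell)\otimes D$ on the universal projective bundle over
$N\times C_\ga$.

\begin{stm}{Lemma}\label{smooth}
This section is transverse to zero, so $\hat N$ is smooth of dimension
$\dim N+1$. Every fiber of $\hat N\to A_\ga\times C_\ga$ has dimension $q$.
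\end{stm}

\begin{pf}
By \re{gl} we may check transversality over $N^+$. Its tangent space is
$\Hy^1$ of the complex $\mathcal D=[\End F\to\End F\otimes D]$. The group
$\Hy^2(\mathcal D(-t))$ is dual to the space of Higgs maps
$F\to F\otimes KD^{-1}(t)$, which vanishes by stability. So $\Hy^1(\mathcal D)$
surjects on the cokernel of $\ad\phi_t$. The image of $\ad\phi_t$ is accounted
for by moving $\ell$, and transversality follows.

The fibers therefore have dimension at least $q$. Since the map is proper and
$\C^\times$ contracts $A_\ga$ to the origin, it is enough to bound the fiber
over $(0,t)$. Because $b\ge2g+2$, some reduced divisor linearly equivalent to
$B$ contains $\pi(t)$. Let $B'$ be its preimage in $C_\ga$, so that $\phi$ is
a 1-form with simple poles on $B'$. If $\phi$ is nilpotent, there are full
flags at the points of $B'$ lowered by its residues, and the flag at $t$ may
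be chosen to begin with $\ell$.

Such data form the nilpotent cone in the cotangent stack of the stack of
parabolic bundles. This cone is isotropic \cite{bkv}, so its dimension is at
most
$$r^2m(g-1)+\tbinom r2mb=q+g-1 .$$
Passing to the coarse space of stable objects adds 1, and fixing the
determinant subtracts $g$.
\end{pf}

We use Ng\^o's support theorem in the following form
\cite[7.2.2, 7.2.3]{ngo}.

\begin{stm}{Theorem}\label{ngo}
Let $f:X\to Y$ be a projective morphism of smooth varieties with fibers of
dimension $q$. Let $\mathsf P$ be a smooth commutative group scheme over $Y$
of relative dimension $q$, with polarizable Tate module, acting on $X$ with
affine stabilizers. Let $\Ga$ act through sections of $\mathsf P$. If $Z$ is
the support of a simple summand of $(Rf_*\C)_\ka$, then $\codim Z$ is at most
the dimension $\delta$ of the affine part of $\mathsf P$ at a general point of
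$Z$. In case of equality, $(R^{2q}f_*\C)_\ka$ has, near that point, a nonzero
direct summand supported on $Z$.
\end{stm}

The groups $\mathsf P_a$ acting on $N\to A_\ga$ satisfy these hypotheses
\cite{dc}, \cite[\S2]{ms1}. Locally over $C_\ga$, tensoring with a line bundle
on $T_a$ changes the gluing of $F$ by an invertible polynomial in $\phi$,
which preserves every eigenline. So the action lifts to $\hat N$. By
\re{smooth}, the hypotheses also hold for $\hat N\to A_\ga\times C_\ga$.

\begin{stm}{Proposition}\label{strict}
Let $\De=\langle\ga,\ka\rangle$. If $|\De|$ does not divide $n$, the
$\ka$-parts of the direct images from $N$ and $\hat N$ vanish. Otherwise they
have strict supports $Z_\De$ and $Z_\De\times C_\ga$ respectively, where
$Z_\De$ is the image of $A_\De$ in $A_\ga$.
\end{stm}

\begin{pf}
Let $Z\subset A_\ga$ be irreducible. Let the reduced components of its general
spectral curve have degrees $k_1,\dots,k_s$ over $C_\ga$ and geometric genera
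$g_1,\dots,g_s$. Then $\delta=q+g-\sum g_i$. The Severi inequality says that a
family of integral spectral curves of degree $k_i$ and genus $g_i$ has
dimension at most $g_i+k_imb-1$; see \cite{cl}. Apply it to the translates of
the curves in $Z$ by $H^0(C,D)$, a space of dimension $g-1+b$. With \re{dims}
this gives
$$\codim Z\ \ge\ \delta+\bigl(n-m{\textstyle\sum}k_i\bigr)b+s-1 .$$
So $\codim Z\ge\delta$, with equality only if the general curve is integral.

Suppose first that $Z$ is a support for the $\ka$-part from $N$. By \re{ngo}
equality holds. For general $a\in Z$, the bundle $\ka$ is then trivial on
$S_a$, by \re{integral}. So $S_a\to C_\ga$ lifts to $C_\De$. Hence $|\De|$
divides $n$, and $Z\subset Z_\De$.

By \re{open}, the sheaf $(R^{2q})_\ka$ is generically on $Z_\De$ the local
system attached to the cover $\iota:A_\De\to Z_\De$ and a character $\chi$ of
$\Gal(C_\De/C_\ga)$. Its intermediate extension is, up to shift, the sheaf
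$(\iota_*\C)_\chi$, as $A_\De$ is smooth and $\iota$ is finite. By the
decomposition theorem this sheaf is a direct summand of $(R^{2q})_\ka$.

For general $a\in Z$, the Galois group acts freely on $\iota^{-1}(a)$, since a
polynomial with nontrivial stabilizer has a non-reduced norm. So
$(\iota_*\C)_\chi$ has nonzero stalk at $a$. By \re{integral} it accounts for
the whole stalk of $(R^{2q})_\ka$. But it has no local sections supported on a
proper subvariety of $Z_\De$. The last assertion of \re{ngo} therefore forces
$Z=Z_\De$.

Now let $Z'$ be a support for the $\ka$-part from $\hat N$, and let $Z$ be its
projection to $A_\ga$. Then
$$\delta\ge\codim Z'\ge\codim Z\ge\delta .$$
So $Z'=Z\times C_\ga$, and the general curve of $Z$ is integral. Near a general
point $(a,t)$ of $Z'$ the eigenvalues of $\phi_t$ are distinct, and $\hat N$
is a disjoint union of $r$ copies of $N\times C_\ga$. Hence $Z$ is a support
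for $N$, and the first case applies.
\end{pf}

\section{The general fibers}\label{generic}

Assume that the order of $\De=\langle\ga,\ka\rangle$ divides $n$, and take $U$
as in \re{open}. We shrink it freely, so that all direct images over it have
locally constant cohomology. Let $\rho:S\to U\times C$ be the family of
normalized spectral curves. Put $v=q_\De$, and let $\cV$ be the local system
on $U$ with fibers $H^1(S_a)/H^1(C)$. It is symplectic of rank $2v$.

Let $W\subset U\times C$ be the open set where the $n$ eigenvalues of the
Higgs field are distinct, and let $W'=\rho^{-1}(W)$. All of this depends only
on $\De$.

Put $\hat X=\hat N/G_\ga$. A point of $\hat X$ determines a point $t\in C$ and
an eigenline $\ell\subset E_t$, where $E=\pi_*F$. Over $W$ we have
$\hat X=X\times_UW'$. Consider the $\Ga$-invariant class
$$x=c_1(\ell)-\tfrac1nc_1(E_t)\in H^2(\hat X),$$
which does not depend on the choice of universal bundle.

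\begin{stm}{Proposition}\label{general}
There are a class $\nu\in H^1(W',\cV)$, depending only on $\De$, and
isomorphisms
$$\mathcal H^{\,j-v-\dim U}(\cK)|_U\cong\La^j\cV\otimes\cL_{d\ka}
\qquad(j\in\Z),$$
with the following property. On the pull-back of $\cK$ to $W'$, cup product
with $x$ has order $\le1$, and its symbol is the wedge product with $\nu$.
\end{stm}

\begin{pf}
Write $f:X\to U$ for the restriction of the Hitchin map.

\emph{The range of degrees.} By \re{integral}, the top cohomology sheaf of
$\cK|_U$ lies in degree $2q_\ga-\dim X$. By \re{dims} this equals $v-\dim U$,
and by \re{open} the sheaf is $\cL_{d\ka}$. The Verdier dual of $\cK$ is its
complex conjugate, and by \re{strict} it is supported on the closure of $U$.
So the degrees of $\cK|_U$ are symmetric about $-\dim U$. The lowest is thus
$-v-\dim U$, exactly $2v$ below the top.

\emph{Classes of degree one.} Let $Y_a$ be the variety of line bundles $L$ on
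$S_a$ with $\det\rho_*L\cong\Xi$. Its components are translates of an abelian
variety, permuted transitively by $\Ga$, and $H^1(Y_a)^\Ga=\cV_a$. Direct image
defines a map $Y\to X$ over $U$, and hence a restriction map
$$\cR=(R^1f_*\C)^\Ga\longrightarrow\cV .$$
This is surjective. Indeed, for a loop $\lambda$ in $W'_a$, the slant product
$x/\lambda$ lies in $\cR_a$. On $Y_a$ the line $\ell$ is a fiber of the
Poincar\'e bundle, while $\det E$ is constant and contributes nothing. The
slant products of the Poincar\'e class span $\cV_a$, since $H_1(W'_a)$
surjects on $H_1(S_a)$.

\emph{Freeness.} The identity component $\mathsf P^0$ of the group
$\mathsf P_a$ acts on $X_a$. It acts compatibly on $Y_a$, and transitively on
each component. For $w\in H_1(\mathsf P^0)$, pull-back by the action followed
by slant product with $w$ is a derivation $i_w$ of $H^*(X_a)$ of degree $-1$.
These derivations anticommute with each other and commute with $\Ga$. For
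$\xi\in\cR_a$, the class $i_w\xi$ lies in $H^0(X_a)^\Ga=\C$. It can be
computed on $Y_a$, so it depends only on the image of $\xi$ in $\cV_a$.

Choose $\xi_1,\dots,\xi_{2v}\in\cR_a$ lifting a basis of $\cV_a$, and choose
$w_j$ with $i_{w_j}\xi_k=\delta_{jk}$. These operators generate a Clifford
algebra acting on $H^*(X_a)_\ka$. Therefore
$$H^*(X_a)_\ka=\La^*(\xi_1,\dots,\xi_{2v})\otimes H_0,\qquad
H_0=\textstyle\bigcap_j\ker i_{w_j}.$$
As the range of degrees is $2v$, the space $H_0$ must be exactly the part of
lowest degree. If $\xi\in\cR_a$ maps to zero in $\cV_a$, then multiplication by
$\xi$ anticommutes with each $i_{w_j}$. It thus preserves $H_0$ while raising
the degree, so it kills $H_0$, and hence all of $H^*(X_a)_\ka$.

So $\cR$ acts on the cohomology sheaves of $\cK|_U$ through $\cV$, and they
form a free $\La^*\cV$-module on the lowest one. Since $\La^{2v}\cV$ is
trivial, the lowest is isomorphic to the highest, which is $\cL_{d\ka}$. This
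gives the stated isomorphisms.

\emph{The symbol.} For $s\in W'_a$, restrict $x$ to $X_a\times\{s\}$. The
result is independent of $s$, because $W'_a$ is connected. Its sum over the
$n$ points above a point of $C$ is zero, by the definition of $x$. So it is
zero. Hence $x$ lifts to the truncation $\tau_{\le1}$ of the direct image on
$W'$, and determines a class $[x]\in H^1(W',\cR)$. Cup product carries
$\tau_{\le1}\otimes\tau_{\le j}$ to $\tau_{\le j+1}$. So $x$ has order $\le1$,
and its symbol is multiplication by $[x]$. Let $\nu$ be the image of $[x]$ in
$H^1(W',\cV)$. The symbol is then $\nu\wedge{}$, once any signs are absorbed
into the isomorphisms.

It remains to see that $\nu$ depends only on $\De$. By naturality it may be
computed on $Y$, which lies in some $\Pic^k(S/U)$. On
$\Pic^k(S/U)\times_UW'$, the formula $c_1(L_s)-\frac1nc_1((\rho_*L)_t)$ extends
$x$. As above, it defines a class in $H^1(W',\mathcal W)$, where
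$\mathcal W_a=H^1(S_a)$, and $\nu$ is the image of this class. Over $W'$ the
curve $S$ has a tautological section $s$. Twisting by $\cO(s)$ identifies
$\Pic^k$ with $\Pic^{k+1}$, acts as the identity on $\mathcal W$, and changes
$x$ only by a class pulled back from $W'$. So the class does not depend on
$k$, and therefore not on $d$, $\Xi$ or $\ga$.
\end{pf}

\section{Comparison of the sectors}\label{compare}

Put $X_1=(N\times C_\ga)/G_\ga$. There are proper maps
$$\hat X\overset p\longrightarrow X_1\overset\pi\longrightarrow X\times C$$
between smooth varieties of equal dimension, the second being \'etale. Let
$\hat\cK$ and $\cK_1$ be the $\ka$-parts of the direct images on $A\times C$ of
the constant sheaves on $\hat X$ and $X_1$, shifted by $\dim X$. Pull-back and
Gysin maps relate them to each other and to $\cK_C$.

\begin{pf}[ of \re{key}]
If $|\De|$ does not divide $n$, all the complexes vanish by \re{strict}.
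Otherwise $\cK$ has strict support $\overline U$, and $\hat\cK$ has strict
support $\overline U\times C$, since they are summands of finite direct images
of the complexes in \re{strict}.

The component of order 2 of $x:\hat\cK\to\hat\cK[2]$ consists of morphisms of
perverse sheaves. By \re{general} they vanish over $W$, so by \re{ext} they
vanish everywhere. Thus $x$ has order $\le1$. Let $\mathsf x$ be its symbol,
which consists of classes in $\Ext^1$.

On $X_1$, let $x_1,\dots,x_r$ be the Chern roots of
$\bar F=F\otimes(\det E)^{-1/n}$, and let $\lambda=c_1(D)$. By \re{smooth} and
the formula for integration over a projective bundle,
$$p_*(x^k)=\sum_ix_i^k\prod_{j\ne i}\frac{x_j-x_i+\lambda}{x_j-x_i}
=k!\,\ch_k\bar F+\lambda f_k .$$
Here we have used $\lambda^2=0$, and $f_k$ is a symmetric polynomial of degree
$k-1$ in the $x_i$. Cup product with $p_*(x^k)$ on $\cK_1$ is the composite
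$p_*\circ x^k\circ p^*$, which has order $\le k$. And $\lambda$ comes from the
base. By induction on $k$, therefore, $\lambda f_k$ has order $\le k-1$ and
$\ch_k\bar F$ has order $\le k$. Since $\ch_k\bar\E=\pi_*\ch_k\bar F$, it
follows that $u_k$ has order $\le k$, with symbol
\begin{equation}\label{symbol}
\frac1{k!}\,(\pi p)_*\circ\mathsf x^k\circ(\pi p)^* .
\end{equation}

Now take two triples as in \re{modules}. They have the same $\De$ and the same
$\cL_{d\ka}$. So \re{general} gives isomorphisms $\theta$ between the
cohomology sheaves of their complexes over $U$, whose pull-backs to $W'$
commute with the symbol of $x$. Over $W$ we have
$\hat\cK=\rho_*\rho^*\cK_C$, and $(\pi p)^*$ and $(\pi p)_*$ are the unit and
trace maps of the \'etale cover $\rho$. Hence $\hat\theta=\rho_*\rho^*\theta$
commutes with these two maps and with $\mathsf x$.

By \re{ext}, $\theta$ and $\hat\theta$ extend to isomorphisms of the perverse
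cohomology sheaves on $A$ and $A\times C$. The three commutation relations
are equations in $\Hom$ and $\Ext^1$, so by \re{ext} again they persist.
Therefore $\theta$ commutes with \re{symbol}.
\end{pf}

\section{Removing the poles}\label{poles}

Write $M_d(D)$ and $M_d(K)$ to distinguish the two kinds of Higgs field. The
second space is the locus in the first where the residues along $B$ vanish.
Following Maulik and Shen \cite[\S4]{ms1}, consider the $\Ga$-invariant
function
$$\mu=\sum_{t\in B}\tr\bigl((\res_t\phi)^2\bigr)$$
on $M_d(D)$. It is pulled back from a linear function on the Hitchin base,
which does not depend on $d$.

\begin{stm}{Lemma}\label{morse}
On $M_d(D)^\ga$, the function $\mu$ is Morse--Bott with critical locus
$M_d(K)^\ga$. The normal bundle is $\bigoplus_{t\in B}(\End_0E_t)^\ga$, and the
Hessian is the trace form.
\end{stm}

\begin{pf}
Let $\mathcal D_0$ be the trace-free deformation complex of $(E,\phi)$. The
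group $\Hy^2(\mathcal D_0(-B))$ is dual to the space of trace-free
endomorphisms of $(E,\phi)$, which is zero. So the tangent space surjects on
the sum of the cokernels of $\ad(\res_t\phi)$ in $\End_0E_t$. The differential
of $\mu$ factors through this sum, as pairing with the residues. It is thus
nonzero unless all residues vanish. Where they do vanish, the same
surjectivity says that they vanish transversely. This proves the case
$\ga=0$. The general case follows by taking fixed points, as $\mu$ is
invariant.
\end{pf}

\begin{stm}{Proposition}\label{keyK}
Theorem \re{key} also holds for Higgs fields with values in $K$.
\end{stm}

\begin{pf}
Let $\Phi$ be the vanishing cycle functor of $\mu$, normalized to be exact for
the perverse $t$-structure. By \re{morse}, it takes the constant sheaf on
$M_d(D)^\ga$, shifted by the dimension, to a rank one local system on
$M_d(K)^\ga$, shifted by the dimension. That local system is
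$\bigotimes_{t\in B}o_t$, where $o_t$ is the orientation system of the
quadratic bundle $(\End_0E_t)^\ga$.

This bundle is defined, $\Ga$-equivariantly, over all of $M_d(K)^\ga\times C$.
Since $C$ is connected, the $o_t$ are equivariantly isomorphic to one another.
Since $b$ is even and $o_t^{\otimes2}$ is trivial, their product is
equivariantly trivial.

The functor $\Phi$ commutes with proper direct image, with smooth pull-back,
and with cup product by cohomology classes of the total space. It therefore
takes $\cK$, $\cK_C$ and $u_k$ for $D$ to their counterparts for $K$. Being
exact, it preserves orders and symbols. Apply it to the isomorphisms of
\re{key}.
\end{pf}

Higgs fields will take values in $K$ from now on. The degree $j$ part of
$H_d(\ga,\ka)$ is $\Hy^{\,j-\dim M_d}(A,\cK)$, and $P_k$ is the image of the
perverse truncation in degrees $\le k-\frac12\dim M_d$. The hypercohomology of
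$\cK_C$ is the tensor product of that of $\cK$ with $H^*(C)$. Taking K\"unneth
components in \re{keyK} gives the following.

\begin{stm}{Corollary}\label{graded}
A universal class of weight $k$ raises the perverse filtration on each sector
by at most $k$. Under the hypotheses of \re{modules},
$\gr^PH_d(\ga,\ka)\cong\gr^PH_{d'}(\ga',\ka')$ as bigraded $\U$-modules.
\end{stm}

\section{Splitting the perverse filtration}\label{split}

Call a graded, filtered $\U$-module \emph{split} if its filtration comes from
a second grading, compatible with the first, for which the universal classes
of weight $k$ act homogeneously with degree $k$. Such a module is isomorphic
to its associated graded.

\begin{stm}{Lemma}\label{summand}
The image of an idempotent endomorphism of a split module $H$, preserving
degree and filtration, is split.
\end{stm}

\begin{pf}
Write the idempotent as $\varepsilon=\varepsilon_0+\varepsilon_{-1}+\cdots$
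according to the second grading. Since the universal classes are homogeneous,
$\varepsilon_0$ is $\U$-linear. It is idempotent, and its image is
$\gr(\varepsilon H)$. The filtered $\U$-linear map
$\varepsilon_0:\varepsilon H\to\varepsilon_0H$ induces the identity on
associated graded modules, so it is a filtered isomorphism.
\end{pf}

The $P=W$ theorem for $\SL(r)$, in degree prime to $r$, says that the
diffeomorphism with the twisted character variety takes $P_k$ to
$W_{2k}=W_{2k+1}$, where $W$ is the weight filtration. It is proved in rank 2
in \cite{dchm}, in prime rank by \cite{dcms} together with \cite{ms2} or
\cite{hmms}, and in composite rank in \cite{oai}; see also \cite{su}.

Deligne's splitting of a mixed Hodge structure is compatible with cup
products. And Shende \cite{she} has shown that the universal classes of weight
$k$ on the character variety have Hodge type $(k,k)$. Hence the cohomology of
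the $\SL(r)$ moduli space is split, as a module over its own universal
classes.

\begin{stm}{Proposition}\label{allsplit}
Every sector $H_d(\ga,\ka)$ is split.
\end{stm}

\begin{pf}
Let $M'$ be the $\SL(r)$ moduli space of degree $d$ on $C_\ga$, with
determinant chosen so that $M'\subset N$. Let $Q$ be the group of
$L\in\Jac C_\ga$ with $\Nm L^r$ trivial, and let $A'$ be the space of 1-forms
on $C_\ga$ with zero trace. Tensor product and addition define finite \'etale
surjections
$$M'\times Q\times A'\longrightarrow N\longrightarrow M_d^\ga ,$$
covering finite maps of Hitchin bases. Pull-back, trace and projection to the
$\ka$-part therefore exhibit $H_d(\ga,\ka)$, up to shifts, as the image of an
idempotent on the filtered $\U$-module $H^*(M')\otimes H^*(Q)$. The filtration
on this module is the product of the perverse filtration on the first factor
and the filtration by degree on the second. Grade it accordingly.

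The class $c_1(\bar F)$ is obtained from $c_1(F)$ by applying
$1-\frac1m\pi^*\pi_*$, which kills $H^0(C_\ga)$ and $H^2(C_\ga)$. Since the
determinant is fixed on $M'$, the class $\eta=c_1(\bar F)/r$ lies in
$H^1(Q)\otimes H^1(C_\ga)$. Now $\ch\bar\E$ pulls back to
$\pi_*(e^\eta\ch\bar\E')$, whose part of degree $2k$ is homogeneous of degree
$k$ for our grading. So the module is split, and \re{summand} applies.
\end{pf}

Together, \re{graded} and \re{allsplit} prove Theorem \re{modules}.

\section{The ring structure}\label{rings}

The remaining products are controlled by a count of degrees. For the
untwisted cohomology the next statement is due to Wen \cite{wen}.

\begin{stm}{Lemma}\label{square}
In \re{orb}, any two sectors other than $H_d(0,0)$ have product zero.
\end{stm}

\begin{pf}
If $\ga\ne0$, the sector $H_d(\ga,\ka)$ vanishes in degrees below $2c_\ga$, and
$2c_\ga\ge n^2(g-1)$. The same bound holds for $H_d(0,\ka)$ with $\ka\ne0$,
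since it is isomorphic to $H_d(\ka,\ka)$ by \re{modules}. So the product has
degree at least $2n^2(g-1)$, which exceeds $\dim M_d$.

On the other hand, $M_d^\ga$ retracts on its nilpotent cone, whose real
dimension is the complex dimension of $M_d^\ga$. So every sector vanishes in
degrees above $\dim M_d^\ga+2c_\ga=\dim M_d$.
\end{pf}

\begin{pf}[ of \re{main}]
Let $\ga\in\Sigma$ and $\delta\in\Sigma^\perp$. The sectors
$$H_d(\ga,\tfrac ed\ga+\delta)\qquad\hbox{and}\qquad
H_e(\delta,\tfrac de\delta+\ga)$$
satisfy the hypotheses of \re{modules}. Indeed, the subgroup generated is
$\langle\ga,\delta\rangle$ in both cases, and the degree times the character
is $e\ga+d\delta$ in both cases. Summing gives an isomorphism of graded,
filtered $\U$-modules between the two sides.

Rescale it to take $1$ to $1$. By Markman's theorem $R_d$ and $R_e$ are
quotients of $\U$. So the isomorphism restricts to a ring isomorphism
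$R_d\cong R_e$ preserving the universal classes, and it respects the action of
these rings on the other sectors. By \re{square} there are no other products.
\end{pf}

\begin{pf}[ of \re{structure}]
By \re{square}, it suffices to identify $H^*(M_d)_\ka$ as a $\U$-module for
$\ka\ne0$. By \re{modules} it is $H_d(\ka,\ka)$. Take $\ga=\ka$ and
$\De=\langle\ka\rangle$, so that this is the $G_\De$-invariant part of
$H^*(N)_\ka$, shifted by $2c_\De$.

The determinant map on $N$ has connected fibers, so it identifies the
components of $N$ with $\Pi(C_\De)$. By \re{components}, $H^0(N)_\ka$ is
spanned by a nowhere vanishing function, on which $G_\De$ acts by the character
$\pm d\ka$, the sign being universal. Multiplication by this function
identifies $H^*(N)^\Ga$ with $H^*(N)_\ka$. So $H_d(\ka,\ka)$ is the isotypic
part of $H^*(N)^\Ga$ for $\mp d\ka$. As $\ka$ runs over the generators of
$\De$, this runs once over the faithful characters of $G_\De$.

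Finally, apply \re{gl} both to $C_\De$ in rank $r$ and to the cover
$C_\De\to C$. This gives
$$R'\otimes H^*(\Jac C_\De)\cong H^*(N^+)\cong H^*(N)^\Ga\otimes H^*(J).$$
Restriction to $N$ is the quotient by the ideal generated by $H^1(J)$. Hence
$H^*(N)^\Ga\cong R'\otimes\La^*V_\De=\Omega_\De$. The universal classes
restrict as in the proof of \re{allsplit}, and after rescaling $V_\De$ this is
the rule \re{rule}.
\end{pf}

\begin{pf}[ of \re{generators}]
By Markman's theorem on $C_\De$, the ring $\Omega_\De$ is generated by the
K\"unneth components of $\ch_k\bar F$ for $1\le k\le r$. The homology of
$C_\De$ is the sum of its $G_\De$-invariant part and a copy of $V_\De$. The
components along the first summand are images of universal classes, by
\re{rule}. Those along the second span the image of $V_k$. So
$\La^*(V_1\oplus\dots\oplus V_r)$ generates $\Omega_\De$ as an $R_d$-module.
Since $R_d$ acts by $G_\De$-invariant classes, the same is true of the parts
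marked $\circ$.
\end{pf}

When $n$ is prime, the answer is especially simple. Then $r=1$ and
$\Omega_\De=\La^*V_\De$, and \re{rule} sends $\ch\bar\E$ to
$n+\frac12\pi_*\eta^2$. So the universal class of degree 2 acts on the variant
cohomology as a multiple of the symplectic form of $V_\De$, and all the others
act as zero. In composite rank, by contrast, \re{rule} shows that the higher
universal classes of the covers take part.

For $n=2$ the variant cohomology consists of $2^{2g}-1$ copies of
$\La^{\rm odd}\C^{2g-2}[4-4g]$, in agreement with Hitchin's Betti numbers
\cite{hit}. Its primitive classes form a minimal set of additional generators.
Combined with the relations of \cite{ht2} for $R_d$, this gives a complete
presentation of the ring.

\end{document}
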